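# Semi-orthogonal decompositions and subtle cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which large cardinal axioms govern the existence of semi-orthogonal decompositions in the stable homotopy category, and in the derived categories of a finite-dimensional hereditary algebra and of a countable commutative ring. Singly generated localizing subcategories are closed under arbitrary intersections if and only if the class of ordinals is subtle. Every localizing subcategory is a cohomological Bousfield class if and only if Vopěnka's principle holds, and this is also equivalent to the coreflectivity of all localizing subcategories. The reflectivity of all colocalizing subcategories implies that the class of ordinals is subtle but, relative to large cardinals, does not imply the weak Vopěnka principle. For hereditary rings, we find the exact consistency strength of the statement that every Ext-orthogonal pair is a derived decomposition.

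## 1 Introduction

Semi-orthogonal decompositions appear in topology as Bousfield localizations, and in representation theory as complete Ext-orthogonal pairs [KS] and derived decompositions [CX]. In each setting it is easy to write down two orthogonal subcategories. The difficulty is to decompose every object along them. For instance, the criterion of Chen and Xi [CX, Theorem 1.2] takes the existence of five-term approximation sequences as a hypothesis. This leads to the following question.

**Question.** When is a localizing or colocalizing subcategory one half of a semi-orthogonal decomposition, and when is it determined by a single object?

For commutative noetherian rings, Neeman's classifications [N1, N3] show that both are always the case. For spectra, the question goes back to Hovey, Palmieri and Strickland [HPS, p. 35]. The closest earlier work is by Casacuberta, Gutiérrez and Rosický [CGR]. For triangulated categories with combinatorial models, they proved from Vopěnka's principle that localizing subcategories are singly generated and coreflective, and that colocalizing subcategories are reflective. For the last conclusion the weak Vopěnka principle suffices [CG]. These papers and [KS] raise four problems.

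- **(P1)** Is every colocalizing subcategory of spectra singly generated, and is every localizing subcategory a cohomological Bousfield class, at least under large cardinal axioms [CGR]?
- **(P2)** Is Vopěnka's principle needed for the coreflectivity of localizing subcategories [CGR]?
- **(P3)** Does the reflectivity of all colocalizing subcategories of spectra imply the weak Vopěnka principle, or any large cardinal principle [CG, Section 3.1]?
- **(P4)** Can an Ext-orthogonal pair in a hereditary Grothendieck category fail to be complete [KS, Remark 2.10]?

The second half of (P1) is the cohomological form of a conjecture of Hovey and Palmieri [HP, Conjecture 9.1]; see [BCHSZ] for a recent discussion. The analogue of the first half for torsion-free classes of abelian groups is false (see [CGR, Introduction]).

We answer all four problems. We work in von Neumann–Bernays–Gödel set theory with global choice, a conservative extension of ZFC. The central axiom is the following known one (see [Ba, BDGM]).

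**Definition 1.1.** The class Ord of ordinals is *subtle* if, for every closed unbounded class $\mathsf C\subseteq\mathrm{Ord}$ and every family of sets $a_\alpha\subseteq\alpha$ with $\alpha\in\mathsf C$, there are $\alpha<\beta$ in $\mathsf C$ such that $a_\alpha=a_\beta\cap\alpha$.

This axiom implies that there are arbitrarily large inaccessible cardinals. It is much weaker than the weak Vopěnka principle, and it relativizes to the constructible universe $L$.

In the next three theorems, $\mathscr T$ is any one of the following categories:

- **(i)** the homotopy category of spectra;
- **(ii)** $\mathscr D(A)$, where $A$ is the path algebra, over any field, of the quiver with vertices $0,\dots,8$ and one arrow $i\to0$ for each $i\ne0$;
- **(iii)** $\mathscr D(\mathbb F_p[x_1,x_2,\dots])$.

**Theorem 1.2.** *The following are equivalent.*

1. *Ord is subtle.*
2. *There is no strictly descending sequence, indexed by Ord, of singly generated localizing subcategories of $\mathscr T$.*
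3. *The intersection of any class of singly generated localizing subcategories of $\mathscr T$ is singly generated.*
4. *Every such intersection is coreflective.*

For colocalizing subcategories we obtain the following answer to (P3) and to the first half of (P1).

**Theorem 1.3.** *Consider the statements:*

- *(a) Every colocalizing subcategory of $\mathscr T$ is singly generated.*
- *(b) Every colocalizing subcategory of $\mathscr T$ is reflective.*
- *(c) Every orthogonal pair in $\mathscr T$ is a semi-orthogonal decomposition.*

*Then the following hold.*

1. *Each of (a), (b) and (c) implies that Ord is subtle.*
2. *If Ord is subtle and there are arbitrarily large supercompact cardinals, then (a), (b) and (c) hold. In particular, they follow from Vopěnka's principle.*
3. *If a measurable limit of supercompact cardinals is consistent, then it is consistent that (a), (b) and (c) hold and the weak Vopěnka principle fails.*

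The next result settles (P2) and the second half of (P1). The implications (1)⇒(4)⇒(3) are from [CGR].

**Theorem 1.4.** *The following are equivalent.*

1. *Vopěnka's principle holds.*
2. *Every localizing subcategory of $\mathscr T$ is a cohomological Bousfield class.*
3. *Every localizing subcategory of $\mathscr T$ is coreflective.*
4. *Every localizing subcategory of $\mathscr T$ is singly generated.*

Applied to module categories, our results answer (P4).

**Corollary 1.5.** *Let $A$ be the algebra in (ii).*

1. *If Ord is not subtle, for example if there is no inaccessible cardinal, then $A\text{-Mod}$ has an Ext-orthogonal pair that is not complete.*
2. *Suppose that Ord is subtle, and that either $V=L$ or there are arbitrarily large supercompact cardinals. Then every Ext-orthogonal pair over every left hereditary ring is a derived decomposition. Consequently, this last statement is equiconsistent with the subtlety of Ord.*
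3. *Vopěnka's principle holds if and only if every abelian subcategory of $A\text{-Mod}$ closed under extensions and direct sums is the left half of a derived decomposition.*

We do not determine how far the supercompact cardinals in Theorem 1.3(2) can be weakened.

The positive results rest on two observations. Elementary embeddings are pure monomorphisms. Since the composite of two phantom maps is zero, a localizing subcategory cannot have all of its objects purely embedded in objects of a smaller one. For the converses, we turn a failure of subtlety into a descending chain of module categories. We carry it over to spectra by writing a diagonal bimodule as a smash product.

Section 2 contains the definitions and the results that we quote. Section 3 proves the positive statements, which also hold for the derived category of any countable or left hereditary ring. Section 4 constructs the counterexamples, and Section 5 completes the proofs.

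## 2 Notation and definitions

### 2.1 Localizing subcategories and Ext-orthogonal pairs

Our triangulated categories are homotopy categories of presentable stable $\infty$-categories, in which diagrams and homotopy colimits are formed. A triangulated subcategory is *localizing* if it is closed under coproducts, and *colocalizing* if it is closed under products. Both kinds are closed under direct summands, and localizing subcategories are closed under homotopy colimits. The smallest ones containing an object $K$ are denoted by $\mathrm{Loc}(K)$ and $\mathrm{Coloc}(K)$, and are called *singly generated*.

For a class $\mathcal S$ of objects, put
$${}^\perp\mathcal S=\{X\mid \mathrm{Hom}(X,S[n])=0\text{ for all }S\in\mathcal S,\ n\in\mathbb Z\},$$
and define $\mathcal S^\perp$ dually. A *cohomological Bousfield class* is a class ${}^\perp Y$ for one object $Y$.

An *orthogonal pair* is a pair $(\mathscr X,\mathscr Y)$ with $\mathscr X={}^\perp\mathscr Y$ and $\mathscr Y=\mathscr X^\perp$. It is a *semi-orthogonal decomposition* if each object $Z$ lies in a triangle $X\to Z\to Y\to X[1]$ with $X\in\mathscr X$ and $Y\in\mathscr Y$. The left halves of such decompositions are exactly the coreflective localizing subcategories, and the right halves are exactly the reflective colocalizing ones [CGR, Theorem 1.4]. Each $\mathrm{Loc}(K)$ is coreflective [CGR, Section 3].

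Let $R$ be a left hereditary ring. *Ext-orthogonal pairs* $(\mathcal X,\mathcal Y)$ in $R\text{-Mod}$ are defined in the same way, using $\mathrm{Hom}$ and $\mathrm{Ext}^1$. Such a pair is *complete* if every module $M$ lies in an exact sequence
$$0\to Y_M\to X_M\to M\to Y^M\to X^M\to0$$
with $X_M,X^M\in\mathcal X$ and $Y_M,Y^M\in\mathcal Y$. We use two results of Krause and Šťovíček.

- **(K1)** For a module $K$, let $\mathcal X$ be the smallest abelian subcategory containing $K$ and closed under extensions and direct sums. Then $(\mathcal X,K^\perp)$ is a complete Ext-orthogonal pair [KS, Theorem 2.2].
- **(K2)** Taking $H^0$ identifies localizing subcategories of $\mathscr D(R)$ with abelian subcategories closed under extensions and direct sums. It identifies orthogonal pairs with Ext-orthogonal pairs, and semi-orthogonal decompositions with complete pairs [KS, Propositions 2.4, 2.6 and 2.7].

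By [CX, Theorem 1.2(2)], the derived decompositions of $R\text{-Mod}$ are the complete pairs such that $Y_M=0$ for projective $M$ and $X^M=0$ for injective $M$.

**Lemma 2.1.** *Over a left hereditary ring, every complete Ext-orthogonal pair is a derived decomposition.*

*Proof.* If $M$ is projective, so is the image of $X_M\to M$. Thus $Y_M$ is a summand of $X_M$, and hence is zero. The injective case is dual. $\square$

### 2.2 Large cardinals

A graph is a set with a binary relation. A class of graphs is *rigid* if the only homomorphisms between its members are identities. There are rigid sets of graphs of every cardinality [AR, Theorem 2.65]. *Vopěnka's principle* (VP) says that there is no rigid proper class. The *weak Vopěnka principle* (WVP) says that $\mathrm{Ord}^{\rm op}$ has no full embedding into the category of graphs. We need the following facts.

- **(S1)** VP implies WVP and the existence of arbitrarily large supercompact cardinals [AR, BCMR].
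- **(S2)** WVP is equivalent to the statement that Ord is Woodin [W]. In particular, it implies that every closed unbounded class has a measurable limit point. Measurable cardinals are subtle [Ba], so WVP implies that Ord is subtle.
- **(S3)** Let $\kappa$ be supercompact. Let $\mathcal K$ be a $\Sigma_2$-definable class of structures whose signature and defining parameters lie in $V_\kappa$. Then each member of $\mathcal K$ receives an elementary embedding from a member of $\mathcal K\cap V_\kappa$ [BCMR].

### 2.3 Independent families

**Definition 2.2.** A family of morphisms $\varepsilon_s:X_s\to Z$, indexed by $s\in\mathrm{Ord}$, is

1. *independent* if, for every set $I$ of ordinals and every $r\notin I$, the map $\varepsilon_r$ factors through no object of $\mathrm{Loc}(\bigoplus_{s\in I}X_s)$;
2. *strongly independent* if, for every $r$, there is an object $K_r$ such that $X_s\in\mathrm{Loc}(K_r)$ for all $s\neq r$, and $\varepsilon_r$ factors through no object of $\mathrm{Loc}(K_r)$.

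**Lemma 2.3.**

1. *If $\mathscr T$ has an independent family, then statements (2)–(4) of Theorem 1.4 fail.*
2. *If $\mathscr T$ has a strongly independent family, then statement (4) of Theorem 1.2 and statements (a)–(c) of Theorem 1.3 fail.*

*Proof.* Enumerate all objects as $(W_r)_{r\in\rm Ord}$.

(1) For a class $J$ of ordinals, let $\mathscr L_J$ be the union of the categories $\mathrm{Loc}(\bigoplus_{s\in I}X_s)$ over all sets $I\subseteq J$. It is localizing, and $X_r\in\mathscr L_J$ if and only if $r\in J$.

Every $\varepsilon_r$ would factor through a coreflection of $Z$ onto $\mathscr L_{\rm Ord}$, contrary to independence. So $\mathscr L_{\rm Ord}$ is neither coreflective nor singly generated. If $J=\{r\mid X_r\notin{}^\perp W_r\}$, then $X_r$ distinguishes $\mathscr L_J$ from ${}^\perp W_r$ for each $r$. So $\mathscr L_J$ is not a cohomological Bousfield class.

(2) Let $g_r:Z\to Y_r$ be the reflection onto $K_r^\perp$. Then $g_r\varepsilon_r\ne0$. Put $J=\{r\mid W_r\notin{}^\perp Y_r\}$, and let $\mathscr L$ be either of the categories
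$$\bigcap_{r\in J}\mathrm{Loc}(K_r)\ \subseteq\ {}^\perp\{Y_r\mid r\in J\}.$$
Suppose that $W_r\to Z$ is a coreflection onto $\mathscr L$. If $r\in J$, then $W_r\in\mathscr L\subseteq{}^\perp Y_r$, contrary to the definition of $J$. If $r\notin J$, then $X_r\in\mathscr L$, so $\varepsilon_r$ factors through $W_r\in{}^\perp Y_r$. This contradicts $g_r\varepsilon_r\neq0$. Hence neither category is coreflective, which disproves Theorem 1.2(4), (b) and (c).

Finally, consider the colocalizing subcategory $\bigcup_r\mathrm{Coloc}(\prod_{s<r}Y_s)$. A single generator would lie in $X_r^\perp$ for some $r$, whereas $Y_r\notin X_r^\perp$. Thus (a) fails. $\square$

## 3 Intersections of localizing subcategories

In this section, $\mathscr T$ is the homotopy category of spectra, or $\mathscr D(R)$ for a ring $R$ that is countable or left hereditary. Cardinals used as size bounds are infinite and at least $|R|$.

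### 3.1 Pure monomorphisms

Let $\mathcal G$ consist of the finite spectra, of the perfect complexes, or of the shifts of $R$, in the three respective cases. Put $HX=\mathrm{Hom}(-,X)|_{\mathcal G}$. We call a morphism $f$ *phantom* if $Hf=0$, and a *pure monomorphism* if $Hf$ is injective.

Every $HX$ has projective dimension at most one as a $\mathcal G$-module. This is clear for hereditary rings, and is proved in [CS, N2] in the other cases. So each $X$ lies in a triangle $P_1\to P_0\to X\to P_1[1]$ with $P_0,P_1\in\mathrm{Add}(\mathcal G)$ and with phantom last map. The phantom maps $X\to U$ are those that factor through $P_1[1]$. They form a group naturally isomorphic to $\mathrm{Ext}^1(HX,H(U[-1]))$. Since $\mathrm{Ext}^2(HX,-)=0$ for all $X$, we obtain:

- **(H1)** The composite of two phantom maps is zero.
- **(H2)** Every phantom map $X\to U$ extends along any pure monomorphism $X\to W$ to a phantom map $W\to U$.

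By a *model* we mean a complex of modules or, in the case of spectra, an $\Omega$-spectrum of pointed Kan complexes. Models are first-order structures in a language of size $|R|+\aleph_0$, respectively $\aleph_0$.

A map from an object of $\mathcal G$ to a model is given by finitely many elements satisfying finitely many equations, and so is a null-homotopy. Hence *an elementary embedding of models is a pure monomorphism*. Unions of chains of models are homotopy colimits. The cone of a map between models of size at most $\lambda$ has a model of size at most $\lambda$.

For a localizing subcategory $\mathscr L$, let $\mathrm{Sub}(\mathscr L)$ be the class of objects that admit a pure monomorphism to an object of $\mathscr L$.

**Lemma 3.1.**

1. *If $\mathscr L'$ is triangulated and $\mathscr L\subseteq\mathscr L'\subseteq\mathrm{Sub}(\mathscr L)$, then $\mathscr L'=\mathscr L$.*
2. *Let $X$ be the union of a continuous elementary chain of models $X_i$. If $X_0$ and all cones $X_{i+1}/X_i$ lie in $\mathrm{Sub}(\mathscr L)$, then so does $X$.*

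*Proof.* (1) Let $X\in\mathscr L'$. There is a phantom map $X'\to X$ with cone in $\mathscr L$. Then $X'\in\mathscr L'$, so there is also a phantom map $X''\to X'$ with cone in $\mathscr L$. The composite has its cone in $\mathscr L$, and it is zero by (H1). Thus $X$ is a summand of an object of $\mathscr L$.

(2) We construct a continuous diagram $(W_i)$ in $\mathscr L$ and compatible pure monomorphisms $X_i\to W_i$. At limit stages we take homotopy colimits, which $H$ sends to direct limits.

At a successor stage, put $C=X_{i+1}/X_i$ and choose a pure monomorphism $C\to W$ with $W\in\mathscr L$. The composite $C\to X_i[1]\to W_i[1]$ is phantom. By (H2) it extends to a phantom map $W\to W_i[1]$, whose fibre we call $W_{i+1}$. We obtain a morphism of cofibre sequences from $X_i\to X_{i+1}\to C$ to $W_i\to W_{i+1}\to W$. Both become short exact under $H$, and the outer maps become injective. Hence $X_{i+1}\to W_{i+1}$ is a pure monomorphism. $\square$

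### 3.2 The descending chain condition

The next lemma is a Löwenheim–Skolem argument. As usual, $H_\theta$ denotes the set of sets of hereditary cardinality less than $\theta$.

**Lemma 3.2.** *For every object $K$ there is a cardinal $\mu(K)$ with the following property. Let $\mathscr I$ be an intersection of at most $\kappa$ categories $\mathrm{Loc}(K)$, each with $\mu(K)\le\kappa$. Then every model in $\mathscr I$ of size $\lambda>\kappa$ is the union of a continuous elementary chain of models in $\mathscr I$ of size less than $\lambda$. In particular, $\mathscr I$ is singly generated.*

*Proof.* Use the projective model structure on complexes, or the stable model structure on sequential spectra. Let $J_K$ consist of a set of generating trivial cofibrations, together with the inclusions of cofibrant representatives of the objects $K[n]$ into their cones. Let $\mu=\mu(K)$ bound the size of $J_K$ and of all objects occurring in it.

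Let $X\in\mathrm{Loc}(K)$ be a model. The small object argument gives a relative $J_K$-cell complex $X\to X'$ such that $X'$ is a model in $K^\perp$. The cofibre of any relative $J_K$-cell complex lies in $\mathrm{Loc}(K)$. Hence $X'\in\mathrm{Loc}(K)\cap K^\perp$, and so $X'\simeq0$.

Take a large regular $\theta$ and an elementary submodel $N\prec H_\theta$ containing this cell presentation, with $\mu+1\subseteq N$. Every cell that belongs to $N$ is contained in $N$ and is attached inside $N$. Conversely, each element of $X'\cap N$ involves only cells belonging to $N$. Thus $X\cap N\to X'\cap N$ is again a relative $J_K$-cell complex. Since $X'\cap N\prec X'$, we have $X'\cap N\simeq0$. Therefore $X\cap N\in\mathrm{Loc}(K)$.

Now let $X\in\mathscr I$ have size $\lambda>\kappa$. Choose a continuous chain of submodels $N_i\prec H_\theta$ of size less than $\lambda$ whose union contains $X$ as a subset. Require that $N_0$ contain all ordinals up to $\kappa$ and the cell presentations for all the given $K$. Then $(X\cap N_i)$ is the required chain. By induction on size, $\mathscr I$ is generated by its models of size at most $\kappa$, hence by one coproduct of them. $\square$

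**Proposition 3.3.** *Suppose that Ord is subtle. Let $(K_\alpha)_{\alpha\in\rm Ord}$ be objects, and put $\mathscr I_\kappa=\bigcap_{\alpha<\kappa}\mathrm{Loc}(K_\alpha)$. Then the sequence $(\mathscr I_\kappa)$ is eventually constant, and its final value is singly generated.*

*Proof.* Suppose that it is not eventually constant. Then there is a closed unbounded class $\mathsf C$ of cardinals, all larger than the size of the language, such that for each $\kappa\in\mathsf C$:

- $\mu(K_\alpha)\le\kappa$ for all $\alpha<\kappa$;
- $\mathscr I_{\kappa^*}\ne\mathscr I_\kappa$, where $\kappa^*$ is the next element of $\mathsf C$.

For each $\kappa\in\mathsf C$, some model $M_\kappa\in\mathscr I_\kappa$ of size at most $\kappa$ lies outside $\mathrm{Sub}(\mathscr I_{\kappa^*})$. Otherwise, Lemmas 3.2 and 3.1(2) would give $\mathscr I_\kappa\subseteq\mathrm{Sub}(\mathscr I_{\kappa^*})$ by induction on size. Lemma 3.1(1) would then give $\mathscr I_\kappa=\mathscr I_{\kappa^*}$.

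We may assume that the underlying set of $M_\kappa$ is a subset of $\kappa$. Using Gödel's pairing function, code its elementary diagram as a set $a_\kappa\subseteq\kappa$, uniformly in $\kappa$. By subtlety, there are $\kappa<\lambda$ in $\mathsf C$ with $a_\kappa=a_\lambda\cap\kappa$. Then $M_\kappa$ is an elementary substructure of
$$M_\lambda\in\mathscr I_\lambda\subseteq\mathscr I_{\kappa^*}.$$
So $M_\kappa\in\mathrm{Sub}(\mathscr I_{\kappa^*})$, a contradiction. The last assertion follows from Lemma 3.2. $\square$

### 3.3 Colocalizing subcategories

The following lemma uses the reflection method of [BCMR] and the passage from weak reflections to reflections in [CGR].

**Lemma 3.4.** *Suppose that there are arbitrarily large supercompact cardinals. Then, for every object $Y$, the category ${}^\perp Y$ is singly generated and $\mathrm{Coloc}(Y)$ is reflective. Hence $\mathrm{Coloc}(Y)=({}^\perp Y)^\perp$.*

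*Proof.* Membership of a model in ${}^\perp Y$ says that all maps from cofibrant representatives of its shifts to $Y$ are null-homotopic. Membership in $\mathrm{Coloc}(Y)$ is witnessed by a well-ordered sequence of models, each equivalent to $Y$ or to a shift, fibre or product of earlier terms. Both statements can be verified in a sufficiently large $V_\theta$. So both classes are $\Sigma_2$-definable from $Y$ and $R$.

By (S3), there is a cardinal $\kappa$ such that each nonzero model in ${}^\perp Y$ receives an elementary embedding from a model in ${}^\perp Y\cap V_\kappa$. That model is nonzero by elementarity, so the embedding is a nonzero morphism. Let $K$ be the coproduct of all models in ${}^\perp Y\cap V_\kappa$. For $X\in{}^\perp Y$, the reflection of $X$ onto $K^\perp$ lies in ${}^\perp Y\cap K^\perp=0$. Thus ${}^\perp Y=\mathrm{Loc}(K)$.

Next, fix a cofibrant object $Z$. Regard a map from $Z$ to a model in $\mathrm{Coloc}(Y)$ as an expansion of that model by constants. By (S3), all such maps factor through a fixed set of them. Their product is a map $l:Z\to W$, with $W\in\mathrm{Coloc}(Y)$, through which every map from $Z$ to $\mathrm{Coloc}(Y)$ factors.

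Choose such a map $\mathrm{cone}(l)\to W'$ as well, and let $W''$ be the fibre of $W\to W'$. Then $l$ lifts to $W''$, and the lift factors through $l$. We obtain an endomorphism $e:W\to W''\to W$ with $el=l$. If $g$ is a map from $W$ to $\mathrm{Coloc}(Y)$ with $gl=0$, then $g$ factors through $W\to W'$, so $ge=0$. Taking $g=1-e$ shows that $e$ is idempotent. Its image is a reflection of $Z$. $\square$

**Proposition 3.5.** *Suppose that Ord is subtle and that there are arbitrarily large supercompact cardinals. Then every colocalizing subcategory $\mathscr Y$ is singly generated and reflective.*

*Proof.* Enumerate $\mathscr Y$ as $(Y_\alpha)_{\alpha\in\rm Ord}$. Each ${}^\perp Y_\alpha$ is singly generated by Lemma 3.4. By Proposition 3.3, there is an ordinal $\kappa$ such that ${}^\perp\mathscr Y={}^\perp Y$ for $Y=\prod_{\alpha<\kappa}Y_\alpha$. Hence
$$\mathscr Y\subseteq({}^\perp Y)^\perp=\mathrm{Coloc}(Y)\subseteq\mathscr Y .\qquad\square$$

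## 4 Constructing independent families

The aim of this section is the following result.

**Theorem 4.1.** *Let $\mathscr T$ be one of the categories (i)–(iii). If VP fails, then $\mathscr T$ has an independent family. If Ord is not subtle, then $\mathscr T$ has a strongly independent family.*

Fix a field $k$. In Sections 4.1–4.4, tensor products are over $k$, and
$$\Gamma=k\langle t,y\rangle,\qquad \Lambda=k\langle t,y,d,f_0,f_1\rangle .$$

### 4.1 Tight subcategories

Let $\mathcal A$ be a Grothendieck category. Let $\mathcal W$ be a full subcategory closed under kernels, cokernels and direct sums, and hence under direct limits.

A *$\mathcal W$-chain* in an object $X$ is a continuous ascending chain $(U_i)_{i\le\sigma}$ of subobjects such that $U_\sigma=X$ and each $U_{i+1}/U_i$ embeds into an object of $\mathcal W$. We do not require $U_0=0$.

**Definition 4.2.** The subcategory $\mathcal W$ is *tight* in $\mathcal A$ if all terms of every $\mathcal W$-chain in an object of $\mathcal W$ belong to $\mathcal W$.

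It suffices to check the first term of each chain. If $\mathcal W$ is closed under subobjects, it is tight. Tightness is transitive: if $\mathcal W'$ is tight in $\mathcal W$ and $\mathcal W$ is tight in $\mathcal A$, then a $\mathcal W'$-chain in an object of $\mathcal W'$ lies in $\mathcal W$, and therefore in $\mathcal W'$.

Let $\mathrm{Filt}(\mathcal W)$ be the class of objects with a continuous well-ordered filtration that starts at $0$ and has all its factors in $\mathcal W$.

**Lemma 4.3.** *If $\mathcal W$ is tight, then $\mathrm{Filt}(\mathcal W)$ is closed under kernels, cokernels, extensions and direct sums.*

*Proof.* Only kernels and cokernels need an argument. Let $f:X\to Y$ be a morphism, with filtrations $(X_j)$ and $(Y_i)$. Give $Y^j=Y/f(X_j)$ the image filtration $(Y^j_i)$. We show by induction on $j$ that its factors lie in $\mathcal W$. At a limit ordinal they are direct limits of earlier factors.

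For the successor step, consider $g:X_{j+1}/X_j\to Y^j$. The preimages $U_i=g^{-1}(Y^j_i)$ form a $\mathcal W$-chain, so they lie in $\mathcal W$. The factors of $Y^{j+1}$ are the cokernels of the maps $U_{i+1}\to Y^j_{i+1}/Y^j_i$, and these lie in $\mathcal W$.

Thus $\mathrm{Coker}(f)\in\mathrm{Filt}(\mathcal W)$. The filtration $(X_j\cap\mathrm{Ker}(f))$ of $\mathrm{Ker}(f)$ has the factors $\mathrm{Ker}(g)=U_0\in\mathcal W$. $\square$

### 4.2 Complete modules

A $\Gamma$-module is *complete* if, as a $k[t]$-module, it is isomorphic to $N[[t]]$ for a vector space $N$. A *brick* is a module with endomorphism ring $k$. A *semibrick* is a family of bricks with no nonzero homomorphisms between different members. The next proof is in the spirit of Chase's lemma [Ch].

**Lemma 4.4.** *Let $(Q_s)_{s\in I}$ be a semibrick of complete modules indexed by a set. Then*
$$\mathrm{Hom}_\Gamma\Big(Q_r,\bigoplus_s Q_s\otimes V_s\Big)=V_r$$
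*for all vector spaces $V_s$. The modules $\bigoplus_sQ_s\otimes V_s$ form a tight subcategory $\mathcal W$ of $\Gamma\text{-Mod}$.*

*Proof.* We first claim that a $\mathcal W$-chain $(U_i)$ in a complete module $Q$ has only finitely many distinct terms.

Its factors are $t$-torsion-free and $t$-adically separated. So each $Q/U_i$ is $t$-torsion-free. It is also separated. Indeed, let $x\in U_{j+1}\setminus U_j$ with $j\ge i$. If $x$ were divisible by all $t^n$ modulo $U_i$, then it would be so divisible in $U_{j+1}/U_j$, because $Q/U_{j+1}$ is $t$-torsion-free. Thus every $U_i$ is closed in $Q$.

Suppose that $U_{i_0}\subsetneq U_{i_1}\subsetneq\cdots$. The union $U$ is a term of the chain, hence a complete metric space. By Baire's theorem, some $U_{i_n}$ is open in $U$, so it contains $t^mU$ for some $m$. Since $Q/U_{i_n}$ is $t$-torsion-free, $U_{i_n}=U$. This contradiction proves the claim.

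Apply the claim to the preimages of the finite partial sums of a countable direct sum. It follows that a map from $Q_r$ to a direct sum of members of the semibrick has only finitely many nonzero components. This gives the formula for $\mathrm{Hom}$. Hence $\mathcal W$ is semisimple and closed under kernels and cokernels.

Let $(U_i)$ be a $\mathcal W$-chain in $X\in\mathcal W$. If $X$ is a finite sum of bricks, the chain has finitely many distinct terms. If $U_{i+1}\in\mathcal W$, then $U_i$ is the kernel of a morphism in $\mathcal W$. Descending induction gives $U_0\in\mathcal W$. In general, $U_0$ is the directed union of its intersections with the finite subsums of $X$, so again $U_0\in\mathcal W$. $\square$

To produce semibricks, we combine Przeździecki's linearization of graphs [Pr] with Corner's method of encoding operators in a completion [Co].

**Lemma 4.5.** *To each graph $G$ one can assign a nonzero complete module $Q_G$ so that $\mathrm{Hom}_\Gamma(Q_G,Q_{G'})$ embeds linearly into $k[\mathrm{Hom}(G,G')]$. Consequently, there are complete bricks of arbitrarily large dimension. If VP fails, there is a semibrick of complete modules indexed by Ord.*

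*Proof.* Put $N_G=\bigoplus_Sk[\mathrm{Hom}(S,G)]$, where $S$ runs through the graphs whose vertex set is a subset of $\omega$. Each homomorphism $S'\to S$ acts on $N_G$, by precomposition on the summand indexed by $S$ and by zero on the others.

A linear map $N_G\to N_{G'}$ commuting with these operators is determined by a compatible family of elements $z_S\in k[\mathrm{Hom}(S,G')]$, indexed by the countable induced subgraphs $S\subseteq G$. The size of the support of $z_S$ is nondecreasing in $S$. It attains a maximum at some $S_0$, because countably many such subgraphs have a countable union. Above $S_0$, restriction gives bijections between the supports and preserves coefficients. So the family comes from a unique element of $k[\mathrm{Hom}(G,G')]$.

There are $2^{\aleph_0}$ operators, and $\dim_kk[[t]]\ge2^{\aleph_0}$. Index them, together with the identity, as $\rho_h$, where $h$ runs through a linearly independent subset of $k[[t]]$ and $\rho_1=\mathrm{id}$. Put $Q_G=N_G[[t]]$. Since $k[[t]]\otimes N_G$ embeds into $Q_G$, there is a linear map $y:Q_G\to N_G\subseteq Q_G$ with $y(hn)=\rho_h(n)$.

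A homomorphism $Q_G\to Q_{G'}$ is continuous, hence $k[[t]]$-linear. It maps $N_G=yQ_G$ into $N_{G'}$ and is determined by this restriction. The restriction commutes with every $\rho_h$, which proves the first assertion. The others follow because rigid families of graphs give semibricks. $\square$

### 4.3 Word modules

Assume in this subsection that Ord is not subtle. Then there are a continuous strictly increasing sequence of ordinals $(c_s)_{s\in\rm Ord}$ and sets $a_s\subseteq c_s$ such that
$$a_r\cap c_s\neq a_s\qquad\text{for }s<r.$$
We may assume that $c_0=2$ and that $0\notin a_s$ for all $s$. To arrange this, keep only infinite limit ordinals, shift the given sets by $\xi\mapsto2+\xi$, and add the initial term $c_0=2$, $a_0=\{1\}$.

Put $b_s=a_s\cup\{0\}$. Let $\Pi_r$ be the set of all $\nu\subseteq c_r$ such that, for every $s<r$,
$$\nu\cap c_s\ne a_s,\qquad\text{and}\qquad \nu\cap c_s=b_s\ \text{ only if }\ \nu=b_s .$$
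Then $a_r\in\Pi_r$. For $s\le r$ we have $b_s\in\Pi_r$, and intersection with $c_s$ maps $\Pi_r$ to $\Pi_s$.

Let $\mathcal M_r$ be the category of $k\langle t,y,d\rangle$-modules with a vector space decomposition $M=\bigoplus_{\nu\in\Pi_r}M_\nu$. Morphisms must preserve degrees, but the operators $t,y,d$ need not be homogeneous.

We identify $\mathcal M_0$ with the category of $\Lambda$-modules on which $f_0$ and $f_1$ are commuting idempotents. Here $f_i$ acts on $M_\nu$ as $1$ if $i\in\nu$, and as $0$ otherwise. This subcategory is closed under submodules, so it is tight in $\Lambda\text{-Mod}$.

For each $s$, choose a complete brick $Q_s$ with linearly independent elements $q_*$ and $q_\nu$, where $\nu\in\Pi_{s+1}$. Choose linear forms $\delta^s_\nu$ on $Q_s$ such that
$$\delta^s_\nu(q_*)=\delta^s_\nu(q_\nu)=1,\qquad \delta^s_\nu(q_{\nu'})=0\quad(\nu'\ne\nu).$$

For $M\in\mathcal M_r$ and $u<r$, let $M^{(u)}$ be the sum of the $M_\nu$ with $\nu\notin\{b_v\mid v\le u\}$. For $s\le r$, define
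$$E_s^r(M)=M\ \oplus\bigoplus_{\substack{n\ge1\\ s\le s_1<\dots<s_n<r}}Q_{s_1}\otimes\cdots\otimes Q_{s_n}\otimes M^{(s_n)}.$$
We call the displayed tensors *words* with *letters* $s_1,\dots,s_n$. The *name* of an element of $M_\nu$ is $\nu$, and the name of a word is $a_{s_1}$. We make $E^r_s(M)$ an object of $\mathcal M_s$ as follows.

- An element with name $\nu$ has degree $\nu\cap c_s$.
- On $M$, the operators act as before.
- On words, $t$ and $y$ act through the first tensor factor.
- If $q\in Q_{s_1}$ and $w$ has name $\nu$, then $d(q\otimes w)=\delta^{s_1}_{\nu\cap c_{s_1+1}}(q)\,w$.

The functors $E^r_s$ are faithful and exact, and they preserve direct sums. For $s\le u\le r$ we have
$$E^r_s\cong E^u_sE^r_u .$$
This follows by splitting each word at $u$. Indeed, for $v<u$, the component of degree $b_v$ in $E^r_u(M)$ is exactly $M_{b_v}$, by the definition of $\Pi_r$.

**Lemma 4.6.** *The functor $E=E_s^{s+1}$ is fully faithful, and its image is tight in $\mathcal M_s$.*

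*Proof.* Write $Q=Q_s$ and $M^\circ=M^{(s)}$, so that $E(M)=M\oplus(Q\otimes M^\circ)$. The second summand is the component of degree $a_s$. The components of degrees $b_v$, $v\le s$, are the spaces $M_{b_v}$, and the remaining components add up to $M^\circ$. For $m\in M^\circ$ with homogeneous parts $m_\nu$, $\nu\in\Pi_{s+1}$, we have
$$d(q_*\otimes m)=m,\qquad d(q_\nu\otimes m)=m_\nu. \tag{$*$}$$

By Lemma 4.4, a morphism $E(M)\to E(M')$ has the form $g\oplus(1\otimes h)$, where $g:M\to M'$ is a module map. The first equation in $(*)$ gives $h=g|_{M^\circ}$. The second shows that $g$ preserves the $\Pi_{s+1}$-grading. So $E$ is full.

Let $(U_i)_{i\le\sigma}$ be a chain in $E(M)$ whose factors embed into objects of the image of $E$. Applying Lemma 4.4 in degree $a_s$, we get
$$U_i=U_i'\oplus(Q\otimes N_i),\qquad U_i'=U_i\cap M,\quad N_i\subseteq M^\circ .$$
By $(*)$, the space $U'_i$ contains $N_i$ and the homogeneous parts of all elements of $N_i$.

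An embedding $U_{i+1}/U_i\to E(M')$ again has the form $g\oplus(1\otimes h)$, with $h$ injective. By $(*)$, the map $h$ factors through the natural map $N_{i+1}/N_i\to U'_{i+1}/U'_i$. That map is therefore injective, so $N_{i+1}\cap U'_i=N_i$.

Induction gives $N_i\cap U_0'=N_0$ for all $i$. For $i=\sigma$ this says $M^\circ\cap U'_0=N_0$. Hence $N_0$ is $\Pi_{s+1}$-graded. As $U'_0$ is the sum of $N_0$ and its intersections with the $M_{b_v}$, it is a subobject of $M$ in $\mathcal M_{s+1}$. Finally, $U_0=E(U'_0)$. $\square$

**Proposition 4.7.** *For every $r$, the functor $E_0^r$ is fully faithful, and its image is tight in $\Lambda\text{-Mod}$.*

*Proof.* We use induction on $r$. Successor steps follow from Lemma 4.6 and transitivity. Let $r$ be a limit ordinal. For $u<r$, the modules $V_u=E^r_u(M)$ form a descending chain of submodules of $E_0^r(M)$ with intersection $M$.

Let $\varphi:E_0^r(M)\to E_0^r(M')$ be a morphism. By induction, $\varphi=E_0^u(\varphi|_{V_u})$ for every $u<r$. Thus $\varphi$ restricts to a map $g:M\to M'$ that preserves the intersections of names with each $c_u$. Since $c_r=\sup_{u<r}c_u$, the map $g$ preserves degrees. Every word has all its letters below some $u<r$, so $\varphi=E_0^r(g)$.

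Now let $U$ be a term of a chain in $E_0^r(M)$ whose factors embed into objects of the image of $E^r_0$. By induction, $U\cap V_u$ is a subobject of $V_u$ in $\mathcal M_u$, and
$$U=E_0^u(U\cap V_u)\qquad(u<r).$$
Finitely many distinct elements of $\Pi_r$ remain distinct after intersection with a suitable $c_u$. Hence $U\cap M$ is $\Pi_r$-graded.

An element of $E^r_0(M)$ involves only letters below some $u<r$. Expand it in bases of the spaces $Q_s$, with coefficients in $M$. By the displayed equality, it lies in $U$ if and only if all its coefficients do. Thus $U=E_0^r(U\cap M)$. $\square$

### 4.4 The eight-subspace algebra

A class $\mathcal W$ of modules is *bounded by* an infinite cardinal $\mu\ge|k|$ if every subset of size at most $\mu$ of a member of $\mathcal W$ lies in a submodule of size at most $\mu$ belonging to $\mathcal W$.

**Proposition 4.8.** *Suppose that VP fails (respectively, that Ord is not subtle). Then there are $A$-modules $Z$ and $X_s$, and classes $\varepsilon_s\in\mathrm{Ext}^1_A(X_s,Z)$ for $s\in\rm Ord$, with the following property. For every set (respectively, class) $I$ of ordinals and every $r\notin I$, there are a class $\mathcal W$ of modules and a homomorphism $g:Z\to Y$ such that:*

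- *(a) $\mathcal W$ is bounded, is closed under directed unions, and contains $X_s$ for all $s\in I$;*
- *(b) $\mathrm{Hom}_A(\mathcal W,Y)=0=\mathrm{Ext}_A^1(\mathcal W,Y)$;*
- *(c) $\mathrm{Hom}_A(X_r,Y)=0$ and $g_*\varepsilon_r\ne0$.*

*Proof.* We first work over $\Lambda$. In both cases we find modules $X_s$ and, for given $I$ and $r$, tight subcategories $\mathcal W\subseteq\mathcal W'\subseteq\mathcal M_0$ such that (a) holds, $X_r$ is a simple object of $\mathcal W'$, and $\mathrm{Hom}(X_r,\mathcal W)=0$.

If VP fails, let $(X_s)$ be the semibrick from Lemma 4.5, with $d,f_0,f_1$ acting as zero. Let $\mathcal W$ and $\mathcal W'$ consist of the direct sums of the $X_s$ with $s\in I$ and $s\in I\cup\{r\}$, respectively. Lemma 4.4 gives the required properties.

If Ord is not subtle, let $k(b_s)$ be one-dimensional in degree $b_s$, with $t,y,d$ acting as zero, and put $X_s=E_0^s(k(b_s))$. Let $\mathcal W'$ be the image of $E_0^{r+1}$, and let
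$$\mathcal W=\{E_0^{r+1}(M)\mid M_{b_r}=0\}.$$
Both are tight by Proposition 4.7. They are bounded by any infinite cardinal at least as large as $|r|$ and all $|Q_s|$ with $s\le r$.

For $s\le r$ we have $X_s=E_0^{r+1}(k(b_s))$, because $k(b_s)^{(u)}=0$ for $u\ge s$. For $s>r$, the object $E^s_{r+1}(k(b_s))$ has no component of degree $b_r$. Hence $X_s\in\mathcal W$ for all $s\ne r$. The assertions about $X_r$ follow from full faithfulness.

In both cases, $\mathrm{Hom}(X_r,\mathrm{Filt}(\mathcal W))=0$. Indeed, the preimages of a filtration form a $\mathcal W'$-chain in $X_r$, so each is $0$ or $X_r$. A nonzero map would therefore embed $X_r$ into one factor.

Put $Z=\Lambda$. The element $f_0^2-f_0$ acts injectively on $Z$ and annihilates every $X\in\mathcal M_0$. Thus every linear map $X\to Z$ commuting with $f_0$ is zero. In particular, $\mathrm{Hom}(X,Z)=0$. The group $\mathrm{Ext}^1(X,Z)$ is the cokernel of
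$$\mathrm{Hom}_k(X,Z)\to\mathrm{Hom}_k(X,Z)^5,\qquad\psi\mapsto(x\psi-\psi x)_{x=t,y,d,f_0,f_1}.$$
No nonzero tuple with zero $f_0$-component is in the image. So we can choose $0\ne\varepsilon_s\in\mathrm{Ext}^1(X_s,Z)$ for all $s$.

Let $\mu$ bound $\mathcal W$, and let $K$ be the direct sum of representatives of its members of size at most $\mu$. The category $\mathcal X$ in (K1) satisfies $\mathcal W\subseteq\mathcal X\subseteq\mathrm{Filt}(\mathcal W)$ by Lemma 4.3. Since $\mathrm{Hom}(\mathcal X,Z)=0$, the five-term sequence of $Z$ yields an exact sequence
$$0\to Z\xrightarrow{\,g\,}Y\to X^Z\to0$$
with $Y\in\mathcal W^\perp$ and $X^Z\in\mathrm{Filt}(\mathcal W)$. This proves (b). Applying $\mathrm{Hom}(X_r,-)$ proves (c).

It remains to pass to $A$. Send a $\Lambda$-module $M$ to the representation with $M\oplus M$ at vertex $0$ and $M$ at the other vertices. The eight maps are $(1,0)$, $(0,1)$, $(1,1)$ and $(1,x)$ for the five generators $x$ of $\Lambda$.

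This functor is exact and fully faithful, and it preserves direct sums. Its image consists of the representations $V$ for which $V_1\oplus V_3\to V_0$ and all $V_2\oplus V_j\to V_0$ with $j\ne0,2$ are bijective. The image is thus closed under extensions, so the functor preserves $\mathrm{Ext}^1$. It therefore preserves (a)–(c). $\square$

*Proof of Theorem 4.1 in case (ii).* Regard $\varepsilon_s$ as a morphism $X_s\to Z[1]$. With $K$ as above, each $X_s$ with $s\in I$ is a directed union of summands of $K$, so it lies in $\mathrm{Loc}(K)$. By (b) and (c), the map $\varepsilon_r$ factors through no object of $\mathrm{Loc}(K)$. $\square$

### 4.5 Spectra and polynomial rings

Now let $\mathscr T$ denote the symmetric monoidal stable $\infty$-category in case (i) or (iii), with unit $\mathbb 1$. In case (i), fix a prime $p$. We write $T^\vee$ for the dual of a compact object $T$, and $X/p$ for the cone of $p$ on $X$.

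For a map $u:T\to\mathbb 1$ with $T$ compact, put
$$N(u)=\mathrm{cone}\big(T\xrightarrow{u}\mathbb 1\xrightarrow{u^\vee}T^\vee\big),\qquad e(u):\mathbb 1\xrightarrow{u^\vee}T^\vee\to N(u).$$

**Lemma 4.9.** *There is a sequence $u_1,u_2,\dots$ of such maps for which $e(u_1)\otimes\cdots\otimes e(u_n)$ has nonzero image in $\pi_0\big((N(u_1)\otimes\cdots\otimes N(u_n))/p\big)$ for every $n$.*

*Proof.* In case (iii), take $u_n=x_n$. The assertion follows from $x_1\cdots x_n\notin(x_1^2,\dots,x_n^2)$.

In case (i), start from the map $\mathbb S\to\mathbb S/p$. By induction, it suffices to consider a nonzero map $c:\mathbb S\to C$ to a finite spectrum whose identity is killed by a power of $p$, and to find $u$ with $c\otimes e(u)\ne0$.

By a theorem of Margolis and Lin [Ma, Li], there are no nonzero maps from a shift of $H\mathbb F_p$ to a finite spectrum. Hence $p$ acts both invertibly and nilpotently on $\mathrm{map}(H\mathbb Z,C)$, and this spectrum is zero. So $[\tau_{<m}\mathbb S,C]=0$ for all $m$, and $c$ restricts nontrivially to $\tau_{\ge m}\mathbb S$.

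The spectrum $\tau_{\geq m}\mathbb S$ is the union of finite skeleta with cells in dimensions at least $m$. The groups of maps from finite spectra to $C$ are finite, so the Milnor sequence has no $\lim^1$ term. Therefore $cu\ne0$ for the map $u:T\to\mathbb S$ from one of these skeleta. Equivalently, $c\otimes u^\vee\ne0$ in $\pi_0(C\otimes T^\vee)$. If $m$ was chosen large enough, then $\pi_0(C\otimes T)=0$. This class then remains nonzero in $\pi_0(C\otimes N(u))$. $\square$

Let $P$ be the poset on $\{0,\dots,8\}$ whose only strict relations are $i\prec0$ for $i\neq0$. Its representations over $k$ are the $A$-modules. For $C\in\mathscr T$, let $\Delta(C)$ be the diagram on $P^{\rm op}\times P$ that is constant with value $C$ on the pairs $(x,z)$ with $x\preceq z$, and zero elsewhere. For diagrams $B$ on $P^{\rm op}$ and $B'$ on $P$, put $(B\boxtimes B')(x,z)=B(x)\otimes B'(z)$.

**Proposition 4.10.** *There are diagrams $B,B'$ and an object $C$ such that $B\boxtimes B'\simeq\Delta(C)$, $\pi_0C\ne0$ and $p^2\pi_*C=0$.*

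*Proof.* For a diagram $M$ on $P^{\rm op}\times P$, consider the finitely many *tests*
$$M(x,z)\ \ (x\not\preceq z),\qquad \mathrm{fib}\big(M(0,0)\to M(i,0)\big),\qquad\mathrm{fib}\big(M(i,i)\to M(i,0)\big).$$
They all vanish if and only if $M\simeq\Delta(M(0,0))$. This holds because $\{(x,z)\mid x\preceq z\}$ is upward closed and its nerve is a tree.

Each test has the form $\tau(M)=\hom(D\boxtimes D',M)$. Here $D$ and $D'$ are diagrams of finite spectra, each free on a vertex or the cone of a map between two such diagrams, and $\hom(D,-)$ is right adjoint to $D\otimes-$. In particular,
$$\tau(B\boxtimes B')=\hom(D,B)\otimes\hom(D',B').$$

*Step 1.* Let a map $\varphi:B\boxtimes B'\to\Delta(N)$, a test $\tau$ and a map $u:T\to\mathbb 1$ be given. We construct maps $B\to B_1$ and $B'\to B'_1$ with two properties:

- the map $\tau(B\boxtimes B')\to\tau(B_1\boxtimes B_1')$ is zero;
- the map $\varphi\otimes e(u)$ extends to a map $B_1\boxtimes B_1'\to\Delta(N\otimes N(u))$.

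Consider the counits $V=D\otimes\hom(D,B)\to B$ and $V'=D'\otimes\hom(D',B')\to B'$. By adjunction, a map out of $B\boxtimes B'$ is annihilated by $\tau$ if and only if its restriction to $V\boxtimes V'$ is zero. In particular, $\varphi$ is zero on $V\boxtimes V'$. Let $F\to\mathbb 1$ be the fibre of $u^\vee$, and put
$$B_1=\mathrm{cone}(V\otimes F\to B),\qquad B_1'=\mathrm{cone}(V'\otimes T\to B').$$

The map $V\boxtimes V'\to B_1\boxtimes B'_1$ factors through the tensor product of $V\boxtimes V'$ with the map $\mathbb 1\to T^\vee\otimes\mathrm{cone}(u)$. That map is adjoint to $T\to\mathbb 1\to\mathrm{cone}(u)$, so it is zero. This gives the first property.

The diagram $B_1\boxtimes B_1'$ is the total cofibre of the vertexwise tensor product of the squares
$$\begin{matrix}V\boxtimes V'&\to&B\boxtimes V'\\ \downarrow&&\downarrow\\ V\boxtimes B'&\to&B\boxtimes B'\end{matrix}
\qquad\text{and}\qquad
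\begin{matrix}F\otimes T&\to&T\\ \downarrow&&\downarrow\\ F&\to&\mathbb 1 .\end{matrix}$$
Through $\varphi$, the first square maps to the constant square with value $\Delta(N)$. A null-homotopy on $V\boxtimes V'$ lifts this map to the square with $0$ at the initial vertex and $\Delta(N)$ at the other three. Taking total cofibres, we obtain
$$B_1\boxtimes B_1'\to\Delta(N)\otimes\mathrm{cone}(F\oplus T\to\mathbb 1)\simeq\Delta(N\otimes N(u)).$$
Its restriction to $B\boxtimes B'$ is $\varphi\otimes e(u)$. This gives the second property.

*Step 2.* Start with $B$ and $B'$ free on $\mathbb 1$ at the vertex $0$. Then $B\boxtimes B'$ is free on an element $b$ at $(0,0)$. Let $\varphi:B\boxtimes B'\to\Delta(\mathbb 1)$ send $b$ to $1$. Apply Step 1 repeatedly with the maps $u_n$ of Lemma 4.9, using every test infinitely often, and pass to the colimits.

Every test of the resulting $B\boxtimes B'$ is the colimit of a sequence with infinitely many zero maps, so it vanishes. Hence $B\boxtimes B'\simeq\Delta(C)$ for some $C$.

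At stage $n$, the element $b$ maps to $e(u_1)\otimes\cdots\otimes e(u_n)$. So its image in $\pi_0((B(0)\otimes B'(0))/p)$ is nonzero at every stage. Since $\mathbb 1$ is compact, $\pi_0(C/p)\neq0$. Finally, replace $B$ by $B/p$ and $C$ by $C/p$. $\square$

*Proof of Theorem 4.1 in cases (i) and (iii).* Let $\mathrm{Sp}^P$ be the category of $P$-diagrams of spectra. Let $\Phi:\mathrm{Sp}^P\to\mathscr T$ be the colimit-preserving extension of $B$ along the Yoneda embedding of $P^{\rm op}$. Let $\Psi:\mathscr T\to\mathrm{Sp}^P$ send $W$ to the underlying diagram of spectra of $W\otimes B'$. Both functors preserve colimits. Comparing restrictions along the Yoneda embedding, Proposition 4.10 gives
$$\Psi\Phi\simeq-\otimes C,$$
where $C$ is now regarded as a spectrum.

Take the data of Proposition 4.8 with $k=\mathbb F_p$. We will construct maps $\tilde\varepsilon_s:\tilde X_s\to\tilde Z[1]$ in $\mathrm{Sp}^P$. For given $I$ and $r$, we will then find an object $\tilde K$ such that

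- $\tilde X_s\in\mathrm{Loc}(\tilde K)$ for all $s\in I$;
- $\tilde\varepsilon_r\otimes C$ factors through no object of $\mathrm{Loc}(\tilde K\otimes C)$.

Applying $\Psi$ then shows that $\Phi\tilde\varepsilon_r$ factors through no object of $\mathrm{Loc}(\Phi\tilde K)$. So $(\Phi\tilde\varepsilon_s)$ will be the required family.

*Lifts.* A *lift* of an $A$-module $X$ is a diagram $\tilde X$ of wedges of $0$-spheres with $(\pi_0\tilde X)/p\cong X$. Lifts exist, since a $P$-diagram consists of eight maps subject to no relation. For a representation $M$ of $P$ in abelian groups, let $h^0(\tilde X,M)$ and $h^1(\tilde X,M)$ be the kernel and cokernel of the difference map
$$\prod_{x\in P}\mathrm{Hom}(\pi_0\tilde X_x,M_x)\to\prod_{i\ne0}\mathrm{Hom}(\pi_0\tilde X_i,M_0).$$
These functors preserve products in $M$, and short exact sequences in $M$ give six-term exact sequences. If $pM=0$, then $h^j(\tilde X,M)=\mathrm{Ext}_A^j(X,M)$. The analogous fibre sequence of mapping spectra gives an exact sequence
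$$0\to h^1(\tilde X,\pi_1W)\to[\tilde X,W]\to h^0(\tilde X,\pi_0W)\to0,\tag{$**$}$$
natural in $W\in\mathrm{Sp}^P$. Choose lifts $\tilde X_s$ and $\tilde Z$. Since $h^1$ is right exact, $\varepsilon_s$ has a preimage
$$\tilde\varepsilon_s\in h^1(\tilde X_s,\pi_0\tilde Z)\subseteq[\tilde X_s,\tilde Z[1]].$$

*The generator.* Fix $I$ and $r$. Let $\mathcal W$ and $g:Z\to Y$ be as in Proposition 4.8, with $\mathcal W$ bounded by $\mu$. Let $\tilde K$ be the coproduct of representatives of all lifts of members of $\mathcal W$ of size at most $\mu$.

Let $s\in I$. Each sphere of $\tilde X_s$ at a vertex $i\neq0$ maps into a finite subwedge at $0$. Starting from at most $\mu$ spheres, alternate $\omega$ times between closing under these finite supports and applying the boundedness of $\mathcal W$. The result is a subdiagram of subwedges that lifts a member of $\mathcal W$ of size at most $\mu$. The diagram $\tilde X_s$ is the directed union of such subdiagrams, so $\tilde X_s\in\mathrm{Loc}(\tilde K)$.

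*Detecting $\tilde\varepsilon_r$.* Let $V_x$ be the injective envelope of the abelian group $Y_x$, so that $Y_x=\mathrm{Hom}(\mathbb F_p,V_x)$. Extend the structure maps of $Y$ to obtain a representation $V$. By Brown representability, there is $\tilde Y\in\mathrm{Sp}^P$ with $[-,\tilde Y_x]=\mathrm{Hom}(\pi_0-,V_x)$, compatibly with the structure maps. Put $W=\mathrm{map}(C,\tilde Y)$. Then
$$\pi_nW=\mathrm{Hom}(\pi_{-n}C,V).$$
For any abelian group $G$ killed by $p^2$, the representation $\mathrm{Hom}(G,V)$ is an extension of two products of copies of $Y$. Proposition 4.8(b) and $(**)$ therefore give $\tilde K\in{}^\perp W$. Equivalently, $\tilde K\otimes C\in{}^\perp\tilde Y$.

Choose a surjection $\pi_0C\to\mathbb F_p$, with kernel $G$. It gives an exact sequence
$$0\to Y\to\pi_0W\to\mathrm{Hom}(G,V)\to0.$$
Since $\mathrm{Hom}_A(X_r,Y)=0$, we have $h^0(\tilde X_r,\mathrm{Hom}(G,V))=0$. So $g_*\varepsilon_r$ remains nonzero in $h^1(\tilde X_r,\pi_0W)$.

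By $(**)$, the composite $\pi_0\tilde Z\to Z\to Y\to\pi_0W$ is induced by a map $\tilde g:\tilde Z\to W$, and $\tilde g[1]\circ\tilde\varepsilon_r\neq0$. By adjunction, $\tilde\varepsilon_r\otimes C$ has a nonzero composite with a map to $\tilde Y[1]$. Hence it factors through no object of $\mathrm{Loc}(\tilde K\otimes C)$. $\square$

## 5 Proofs of the main results

**Proof of Theorem 1.2.** Proposition 3.3 gives (1)⇒(2) and (1)⇒(3), and (3)⇒(4) was recalled in Section 2.1.

If Ord is not subtle, Theorem 4.1 gives a strongly independent family. Then (4) fails by Lemma 2.3(2). The categories $\mathscr I_r=\bigcap_{s<r}\mathrm{Loc}(K_s)$ are singly generated by Lemma 3.2, and $X_r\in\mathscr I_r\setminus\mathscr I_{r+1}$. So (2) fails as well. $\square$

**Proof of Theorem 1.3.** Part (1) follows from Theorem 4.1 and Lemma 2.3(2). Part (2) follows from Proposition 3.5, together with (S1) and (S2).

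For (3), assume that there is a measurable limit of supercompact cardinals. Then there is a least measurable cardinal $\kappa$ such that $V_\kappa$ has arbitrarily large supercompact cardinals. Consider the model with sets $V_\kappa$ and classes $V_{\kappa+1}$. Since $\kappa$ is subtle, (a)–(c) hold in this model by part (2).

If WVP held there, (S2) would give a measurable $\delta<\kappa$ that is a limit of cardinals supercompact in $V_\kappa$. These cardinals are also supercompact in $V_\delta$, contrary to the minimality of $\kappa$. $\square$

**Proof of Theorem 1.4.** If VP fails, then (2)–(4) fail by Theorem 4.1 and Lemma 2.3(1).

Assume VP, and let $\mathscr L$ be localizing. By [CGR, Theorem 3.9], it is singly generated and coreflective, so $\mathscr L={}^\perp(\mathscr L^\perp)$. By Theorem 1.3(2), we have $\mathscr L^\perp=\mathrm{Coloc}(Y)$ for some $Y$. Therefore $\mathscr L={}^\perp Y$. $\square$

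**Proof of Corollary 1.5.** Part (1) follows from Theorem 1.3(1) and (K2). Part (3) follows from Theorem 1.4, (K2) and Lemma 2.1.

For (2), let $R$ be left hereditary and let $Y$ be an $R$-module. We claim that ${}^\perp Y\subseteq\mathscr D(R)$ is singly generated. With arbitrarily large supercompact cardinals, this is Lemma 3.4.

Under $V=L$, a theorem of Eklof and Trlifaj [ET] gives a cardinal $\mu$ such that every module $X$ with $\mathrm{Ext}^1(X,Y)=0$ has a filtration $(X_i)$ whose factors have size at most $\mu$ and the same property. By Eklof's lemma, $\mathrm{Ext}^1(X/X_i,Y)=0$, so $\mathrm{Hom}(X,Y)\to\mathrm{Hom}(X_i,Y)$ is surjective. If also $\mathrm{Hom}(X,Y)=0$, then all the factors lie in ${}^\perp Y$. Every complex is the sum of its shifted cohomology modules, so the claim follows.

Now let $(\mathcal X,\mathcal Y)$ be an Ext-orthogonal pair. The localizing subcategory corresponding to $\mathcal X$ is $\bigcap_{Y\in\mathcal Y}{}^\perp Y$. It is singly generated by Proposition 3.3. By (K2) and Lemma 2.1, the pair is a derived decomposition.

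If Ord is subtle, it remains subtle in $L$ with its definable classes. Together with (1), this proves the equiconsistency. $\square$
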